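\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\begin{document}

\title{Generic tuples of sums of two squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $k$-tuples conjecture for sums of two squares for all tuples outside finitely many hyperplanes, which depend only on $k$ and on the prime powers needed to verify local solubility. In particular, if $h_1,\dots,h_k$ are multiples of $4$ which miss a class modulo each prime $p\equiv3\pmod 4$ and satisfy no linear relation with coefficients bounded by $C(k)$, then $n+h_1,\dots,n+h_k$ are all sums of two squares for infinitely many $n$.
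\end{abstract}
\maketitle

\section{Introduction}
Let $\cS$ be the set of sums of two squares, let $\cH=(h_1,\dots,h_k)$ be a tuple of distinct integers, and put
\[S(X;\cH)=\#\{1\le n\le X:\ n+h_1,\dots,n+h_k\in\cS\}.\]
These functions govern the distribution of $\cS$ in very short intervals. Freiberg, Kurlberg and Rosenzweig \cite{FKR}, extending a prediction of Connors and Keating \cite{CK}, conjectured that
\begin{equation}
S(X;\cH)\sim c_{\cH}\frac{X}{(\log X)^{k/2}},\qquad c_\cH>0,\label{eq:Conj}
\end{equation}
unless a congruence prevents this. The \emph{$k$-tuples conjecture} for $\cS$ is the weaker assertion that $S(X;\cH)\to\infty$.

For $\cH=(0,1)$ the order of magnitude in \eqref{eq:Conj} was found by Hooley \cite{HooleyIII} and Indlekofer \cite{Indlekofer}, and Hooley \cite{HooleyII} answered a question of Littlewood by proving the $k$-tuples conjecture for $k=3$. For $k\ge4$ the recent account of Freiberg \cite{Freiberg} records only special tuples, coming from polynomial identities and Pell equations. Matthiesen \cite{Matthiesen} treated patterns such as $n+dh_1,\dots,n+dh_k$ for every $k$, but in her work $d$ varies and is as large as $n$.

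Sieve methods do apply to a fixed tuple, but they reach only a small part of it. Maynard \cite{Maynard} showed that $\gg k^{1/2}$ of the numbers $n+h_i$ lie in $\cS$ for many $n$, and used this to find short intervals with unusually many sums of two squares. We show that all $k$ of them lie in $\cS$ infinitely often, provided that $\cH$ avoids a finite number of hyperplanes.

\section{Tuples of sums of two squares}
\begin{definition}[Admissibility]
The tuple $\cH$ is \emph{$m$-admissible} if for every prime $p\not\equiv1\pmod4$ there is an integer $n_p$ such that each $n_p+h_i$ is a sum of two squares in $\Z_p$ and is not divisible by $p^m$.
\end{definition}
A tuple has no congruence obstruction exactly when it is $m$-admissible for some $m$ (see \cite[Theorem 3.2]{Freiberg}). It is $1$-admissible exactly when the $h_i$ are congruent modulo $4$ and miss a class modulo each prime $p\equiv3\pmod4$.

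For comparison, we collect three known results.
\begin{theorem}\label{theorem:Known}
We have the following.
\begin{enumerate}
\item If $k\le3$ then $S(X;\cH)\to\infty$.
\item If all the $h_i$ are squares then $S(X;\cH)\gg X^{1/2}$.
\item If $\cH$ is $1$-admissible, then for infinitely many $n$ at least $ck^{1/2}$ of the numbers $n+h_i$ lie in $\cS$, where $c>0$ is absolute.
\end{enumerate}
\end{theorem}
Part 1 is from \cite{HooleyII}, part 2 follows on taking $n$ to be a square, and part 3 is from \cite{Maynard}.

\begin{definition}[Genericity]
The tuple $\cH$ is \emph{$C$-generic} if the only integer solution of
\[a_1+\dots+a_k=0,\qquad a_1h_1+\dots+a_kh_k=0,\qquad |a_1|,\dots,|a_k|\le C\]
is $a_1=\dots=a_k=0$.
\end{definition}

\begin{theorem}\label{theorem:Main}
Let $k\ge3$ and $m\ge1$. There is a constant $C=C(k,m)$ such that for every $m$-admissible, $C$-generic $k$-tuple $\cH$ there are infinitely many $n$ for which $n+h_1,\dots,n+h_k$ are all sums of two squares. More precisely,
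\begin{equation}
\limsup_{X\to\infty}\frac{\log S(X;\cH)}{\log X}=1.\label{eq:Limsup}
\end{equation}
\end{theorem}

Thus the $m$-admissible counterexamples to the $k$-tuples conjecture are not Zariski dense, and at most $O_{k,m}(H^{k-1})$ of them lie in $[1,H]^k$. The theorem also applies to very thin families. For example, for \emph{every} integer $b>C(k,1)$ the numbers
\[n+4b,\quad n+4b^2,\quad\dots,\quad n+4b^k\]
are simultaneously sums of two squares infinitely often.

We do not prove the full conjecture. Our argument uses compactness and gives no value for $C(k,m)$. It does not apply to arithmetic progressions or to other tuples packed densely into an interval, so it does not give intervals of length $y$ with more than the $\gg y^{1/2}$ sums of two squares supplied by part 2 of Theorem \ref{theorem:Known}.

\section{Overview}
The proof has a combinatorial half, which concerns bounded functions, and an arithmetic half, which allows us to treat the sparse set $\cS$ as though it were dense.

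If $p\equiv1\pmod4$ is prime, then it suffices to find $n$ with all of $pn+ph_i$ in $\cS$. For bounded functions, Tao's entropy decrement argument \cite{Tao} lets us forget that $pn$ is a multiple of $p$. This leaves the patterns $n+ph_i$ in two variables, which are governed by nilsequences according to Green, Tao and Ziegler \cite{GTLinear,GTZ}. A given nilsequence can bias the count only if $\cH$ satisfies a linear relation of bounded height. Hence a suitable mixture of increasingly generic tuples detects nothing except the density of a set in arithmetic progressions. This gives a finite configuration of positions $j$ and patterns $(j_1,\dots,j_k)$.

Since $\cS$ has density zero, almost all translates $N+j$ of this configuration miss $\cS$ altogether. To overcome this we place each integer in many copies of the configuration. If $wN=c+A$ and $c+wj$ divides $A$, then
\begin{equation}
N+j=(c+wj)\cdot\frac1w\Bigl(1+\frac{A}{c+wj}\Bigr).\label{eq:Identity}
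\end{equation}
We take $A$ highly divisible, as in Maier's method \cite{Maier}, and use many values of $c$ for which all the $c+wj$ are smooth elements of $\cS$. Then only the second factor matters, and we move between copies by multiplying $A$ by rational numbers. (Averages over highly divisible integers are also used in \cite{FKM}.)

The key point is that these moves commute. This permits an iterated Cauchy--Schwarz argument, in the spirit of PET induction \cite{Bergelson}, which needs correlations of a sieve majorant at a number of points depending on $k$ alone, however large the configuration is. The densification method of Conlon, Fox and Zhao \cite{CFZ} then transfers the combinatorial statement to $\cS$. Apart from multiplicativity, all that we need to know about $\cS$ is a pair correlation estimate of Estermann's type \cite{Estermann}.

\section{Generic sequences of tuples}
We will prove the following.
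\begin{theorem}\label{theorem:Sequence}
Let $k\ge3$, and let $\cH_1,\cH_2,\dots$ be $m$-admissible $k$-tuples such that $\cH_l$ is $l$-generic. Then there is an $L$ such that
\[\sum_{l\le L}S(X;\cH_l)\ge X^{1-o(1)}\qquad(X\to\infty).\]
\end{theorem}
If Theorem \ref{theorem:Main} were false, we could choose such a sequence with every $\cH_l$ violating \eqref{eq:Limsup}. Thus Theorem \ref{theorem:Sequence} implies Theorem \ref{theorem:Main}.

We now fix the sequence, and translate each $\cH_l$ so that its least element is $0$. Implied constants may depend on $k$. We write $\E$ for averages and $\|\cdot\|$ for the $L^2$ norm with respect to the uniform probability measure. A positive integer is \emph{good} if it is a sum of two squares in $\Z_p$ for every $p\le k$. The two halves of the proof are as follows.

\begin{proposition}\label{prop:Comb}
Let $\eta>0$. For every sufficiently large integer $z$ there are a finite set $J$ of positive integers, a partition of $J$ into arithmetic progressions (`cells') of difference $z!$ and common length at least $z$, and a random vector $(j_1,\dots,j_k)\in J^k$, such that:
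\begin{enumerate}
\item No element of $J$ has a prime factor $q\equiv3\pmod4$ with $k<q\le z$.
\item Every value of the vector has the form $j_i=p(n+h_i)$, where $p\equiv1\pmod4$ is prime and $(h_i)$ is one of the $\cH_l$, with $\max h_i\le z$.
\item Each $j_i$ is within $\eta$ of uniform on $J$ in total variation. With probability at least $c_0=c_0(k,m)>0$, all the $j_i$ are good.
\item If $\Pi$ denotes averaging on cells, then for all $F_i:J\to[-1,1]$,
\[\Bigl|\E\prod_{i=1}^kF_i(j_i)\Bigr|\le\min_i\|\Pi F_i\|+\eta.\]
\end{enumerate}
\end{proposition}

Put $t=k2^{2^k}$ and $\delta=z^{-1/2}$. We call $B\subseteq J$ a \emph{block} if $|B|\le k$ and
\[\sum_{\substack{q\mid j-j',\ q>z\\ q\equiv3\ (\mathrm{mod}\ 4)}}\frac1q\le\delta\]
for all distinct $j,j'\in B$, the sum being over primes. By (2), the set $\{j_1,\dots,j_k\}$ is always a block.

\begin{proposition}\label{prop:Arith}
Let $z$ be large in terms of $k$, and let $J$ be as above. For all sufficiently large $x$ there are a finite abelian group $Z$, a finite set $\cC$, maps $e_j:\cC\to Z$ for $j\in J$, and random non-negative functions $\nu,\varrho$ on $J\times Z$, with the following properties. Here $f=\varrho\nu$, and $g\in Z$ and $c,c_1,c_2,\ldots\in\cC$ are uniform and independent of each other and of $(\nu,\varrho)$.
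\begin{enumerate}
\item Let $B_1,\dots,B_\ell$ be blocks and $\mathcal I\subseteq B_1\times\dots\times B_\ell$, where $\ell,|\mathcal I|\le t$. For any choice of $j(\mathbf i)\in J$,
\begin{equation}
\E\prod_{\mathbf i\in\mathcal I}\nu\Bigl(j(\mathbf i),\,g+\sum_{a=1}^\ell e_{i_a}(c_a)\Bigr)=1+O(\delta).\label{eq:LF}
\end{equation}
If $|\mathcal I|\le2$ and the $j(\mathbf i)$ are good, the same average with $f$ in place of $\nu$ is $2^{|\mathcal I|}+O(\delta)$.
\item We have $f(j,\cdot)=0$ unless $j$ is good, and $\E(\varrho^A\nu)(j,g)\ll_A1$ for all $j$ and each fixed $A\ge0$.
\item For every block $B$,
\[\E\prod_{j\in B}(\nu\one_{f>0})(j,g+e_j(c))\le O(\delta)+x^{-1+o(1)}\mathcal N_B.\]
Here $\mathcal N_B$ counts the positive integers $N\le x^{1+o(1)}$ which are divisible by every prime $p\equiv1\pmod4$ up to $\max J$ and satisfy $N+B\subseteq\cS$.
\end{enumerate}
The implied constants do not depend on $z$ or $J$.
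\end{proposition}

\section{Mixing for generic tuples}
Let $V$ be the product of the primes $q\equiv3\pmod4$ with $k<q\le z$. Let $z'\ge z$, and let $H\ge(z'!)^3$ be a multiple of $(z!)^2$. Let $J_H$ be the set of integers in $[1,H]$ coprime to $V$. We divide it into cells by cutting $[1,H]$ into $z!$ equal intervals, and these into classes modulo $z!$. For $l\ge3$ and $\cH_l=(h_i)$, put $\kappa_l=1/(l\max h_i)$ and
\[\mathcal D_l=\{\kappa_lH<d\le2\kappa_lH:\ d\equiv1\ (\mathrm{mod}\ 4),\ (d,z'!)=1\}.\]
Let $\Lambda_l(F)$ be the mean of $\prod_iF_i(n+dh_i)$ over the pairs $(n,d)\in\Z\times\mathcal D_l$ for which every $n+dh_i$ lies in $J_H$. The conditions modulo $V$ are preserved when $(n,d)$ is multiplied by a unit. Hence, for fixed $l$ and large $z$, each $n+dh_i$ is within $O(1/l)$ of uniform on $J_H$.

\begin{lemma}\label{lemma:Mixing}
Let $0<\eta<1/3$. There is a finitely supported probability measure $(\lambda_l)$ on the integers $l\ge1/\eta$ such that, if $z$ is sufficiently large, then
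\[\sum_l\lambda_l|\Lambda_l(F)|\le\min_i\|\Pi F_i\|+\eta\]
for all $z',H$ as above and all $F_i:J_H\to[-1,1]$.
\end{lemma}
\begin{proof}
Put $\psi_l=\max(0,|\Lambda_l(F)|-\min_i\|\Pi F_i\|)$. Let $\mathcal K$ be the set of coordinatewise limits of $(\psi_l)_{l\ge3}$ along sequences of data $(z,z',H,F)$ with $z\to\infty$. This set is compact. We will show that the coordinate functions tend to $0$ pointwise on $\mathcal K$ as $l\to\infty$. They then tend to $0$ weakly in $C(\mathcal K)$, so by Mazur's lemma some convex combination of those with $l\ge1/\eta$ is less than $\eta$ throughout $\mathcal K$. This gives the lemma.

Fix a sequence of data and $\epsilon>0$, and take all limits along a non-principal ultrafilter. By symmetry it suffices to show that
\begin{equation}
\lim|\Lambda_l(F)|\le\lim\|\Pi F_1\|+O(\epsilon)\qquad\text{for all large }l.\label{eq:MixGoal}
\end{equation}

\emph{Step 1: decomposition.} By a nilsequence we mean a sequence of functions $n\mapsto\Phi(\gamma(n)\Gamma)$, one for each term of the data, where $G/\Gamma$ is a fixed filtered nilmanifold, $\gamma$ is a polynomial sequence, and $\Phi$ is real with bounded Lipschitz norm. Nilsequences form an algebra which is closed under truncation, and which contains the periodic functions and the Lipschitz functions of $n/H$.

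Choose $[-1,1]$-valued nilsequences whose limiting distances from $F_i$ in $L^2(J_H)$ approach the infimum. They form a Cauchy sequence by the parallelogram law. A diagonal argument therefore gives $F_i^*:J_H\to[-1,1]$ and a $[-1,1]$-valued nilsequence $\phi_i$ such that $\lim\|F_i^*-\phi_i\|\le\epsilon$, and such that $F_i-F_i^*$ is asymptotically orthogonal on $J_H$ to every nilsequence. These choices do not depend on $l$.

\emph{Step 2: reduction to nilsequences.} Fix $l$, let $v\le z$ tend to infinity sufficiently slowly, and split $(n,d)$ into classes modulo $v!$. In a class which contributes, let $\rho_0$ be the indicator of $(d,z'!)=1$ and $\rho_i$ that of $(n+dh_i,V)=1$, each regarded as a function on its progression modulo $v!$ and normalized to have mean $1$. The function $(1+\rho_0+\dots+\rho_k)/(k+2)$ is a pseudorandom measure in the sense of \cite[Section 6]{GTLinear}. Indeed, its correlations are given by the Chinese remainder theorem. The factor at a prime $p>v$ is $1+O(p^{-2})$, except that it is $1+O(p^{-1})$ when two parallel forms coincide modulo $p$.

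We use two results about functions bounded by a multiple of such a measure. If one is asymptotically orthogonal to nilsequences, then its Gowers $U^k$ norm is $o(1)$ \cite[Proposition 10.1]{GTLinear}, \cite{GTZ}. If one has $U^k$ norm $o(1)$, then it contributes $o(1)$ to an average over $k+1$ fixed, pairwise independent linear forms \cite[Proposition 7.1]{GTLinear}. Our forms are $d,n+dh_1,\dots,n+dh_k$.

For each fixed $v$, Step 1 shows that $(F_i-F_i^*)\rho_i$ is asymptotically orthogonal to nilsequences on every class. This persists if $v$ grows slowly. The same holds for $\rho_0-1$ and for $(\rho_i-1)\phi_i$, since $\rho_i-1$ has all its Gowers norms $o(1)$. So we may first replace $F_i$ by $F_i^*$, then replace $F_i^*$ by $\phi_i$ at a cost of $O(\epsilon+1/l)$, and finally remove the $\rho_i$. Thus, up to $O(\epsilon+1/l)$, we are left with the mean of $\prod_i\phi_i(n+dh_i)$ over all $(n,d)$ in the original polygon which lie in the contributing classes modulo $v!$.

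\emph{Step 3: equidistribution.} Apply the factorization theorem (\cite[Theorem 1.19]{GTOrbits}; see \cite[Appendix D]{GTZ} for the limiting form) to the product of the nilmanifolds of the $\phi_i$. We obtain a fixed connected nilmanifold $G/\Gamma$, a fixed integer $q_0$, and a polynomial sequence $\gamma$, with two properties. First, $\gamma(n)\Gamma$ is asymptotically equidistributed on every progression of length $\gg H$ in $[1,H]$. Second, if we cut $[1,H]$ into $q_0$ equal intervals and these into classes modulo $q_0$, then on each piece $E$ we have
\[\phi_i(n)=\Phi_{i,E}(\gamma(n)\Gamma)+O(\epsilon),\]
where the $\Phi_{i,E}$ take values in $[-1,1]$ and have bounded Lipschitz norms.

Let $(n,d)$ run over a product of two progressions of length $\gg H$ on which each $n+dh_i$ stays in one piece $E_i$. We claim that if $l$ is large, independently of these progressions, then
\begin{equation}
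\Bigl|\E_{n,d}\prod_i\Phi_{i,E_i}(\gamma(n+dh_i)\Gamma)-\prod_i\int\Phi_{i,E_i}\Bigr|\le\epsilon.\label{eq:Equi}
\end{equation}
Suppose not. The quantitative Leibman theorem \cite[Theorem 8.6]{GTOrbits} on $(G/\Gamma)^k$ gives horizontal characters $\xi_1,\dots,\xi_k$, not all zero, such that $\sum_i\xi_i(\gamma(n+dh_i))$ has bounded smoothness norm on the product of progressions. We regard the $\xi_i$ as integer vectors. Their size is bounded in terms of $\epsilon$, $G/\Gamma$ and the Lipschitz norms, and so independently of $l$.

Let $\sum_s\alpha_sn^s$ be the horizontal part of $\gamma(n)$. Looking at the coefficients of $n^s$ and $n^{s-1}d$, we find a fixed integer $q\ge1$ such that
\[\|q\,\xi\cdot\alpha_s\|_{\mathbb R/\Z}\ll H^{-s}\qquad(s\ge1)\]
for both $\xi=\sum_i\xi_i$ and $\xi=\sum_ih_i\xi_i$. (Here $q$ and the implied constant may depend on $l$ and on the progressions.) Then $q\,\xi(\gamma(n))$ is nearly constant modulo $1$ on an interval of length $\gg H$, and equidistribution forces $\xi=0$. Hence $\sum_i\xi_i=\sum_ih_i\xi_i=0$. For large $l$, one of the coordinates contradicts the $l$-genericity of $\cH_l$. This proves \eqref{eq:Equi}.

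For fixed $v$, all but an arbitrarily small proportion of the range left by Step 2 can be cut into such products of progressions, so the resulting estimate also holds for slowly growing $v$. Since $n+dh_1$ is nearly uniform on $J_H$, we obtain
\[\lim|\Lambda_l(F)|\le\lim\sum_E\frac{|E\cap J_H|}{|J_H|}\Bigl|\int\Phi_{1,E}\Bigr|+O(\epsilon+1/l).\]
By equidistribution and the uniformity of $\rho_1-1$, the integral is the mean of $\phi_1$ on $E\cap J_H$ up to $O(\epsilon)$. By Step 1, replacing $\phi_1$ by $F_1$ in these means changes the sum by $O(\epsilon)$. Each $E\cap J_H$ is a union of cells when $z\ge q_0$, and \eqref{eq:MixGoal} follows.
\end{proof}

The next lemma is a form of the entropy decrement argument of \cite{Tao}. Let $H_0$ be $(z!)^2$ times a large power of $2$, and put $H_a=2^aH_0$. Fix $l\ge3$, and let $\cP_a$ be the set of primes $p\equiv1\pmod4$ in $(\kappa_lH_a,2\kappa_lH_a]$. For an interval $I$ of length $H_a$, put
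\[\Delta_I(F)=\frac1{H_a}\E_{p\in\cP_a}\sum_n(p\one_{p\mid n}-1)\prod_{i=1}^k(F_i\one_I)(n+ph_i).\]

\begin{lemma}\label{lemma:Entropy}
Let $N/H_A$ be a uniformly random integer in $[1,H_A!]$. Choose $a\in[1,A]$ with probability proportional to $1/\log H_a$, and choose $I$ uniformly from the partition of $(N,N+H_A]$ into intervals of length $H_a$. Then
\[\E_N\sup_{|F_1|,\dots,|F_k|\le1}\E_{a,I}|\Delta_I(F)|\to0\qquad(A\to\infty).\]
\end{lemma}
\begin{proof}
For each $N$ choose extremal functions, which by convexity may be taken to have values $\pm1$. Let $I_A=(N,N+H_A]$, and let $I_a$ be a random half of $I_{a+1}$. Let $X_a\in\{\pm1\}^{kH_a}$ list the values of the $F_i$ on $I_a$. Let $Y_a$ and $Y_a'$ list the residues of the left endpoint of $I_a$ modulo the primes in $\cP_a$ and in $\bigcup_{1\le b<a}\cP_b$ respectively. These residues are uniform and independent.

Write $\mathbb H$ for entropy and $\mathbb I$ for mutual information. By subadditivity, and since forgetting which half was chosen cannot decrease entropy,
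\[\mathbb H(X_{a+1}\mid Y'_{a+1})\le2\mathbb H(X_a\mid Y_a,Y_a')\le2\mathbb H(X_a\mid Y_a')-2\mathbb I(X_a;Y_a).\]
The second inequality uses the independence of $Y_a$ and $Y_a'$. Dividing by $H_{a+1}$ and summing gives $\sum_{a\le A}\mathbb I(X_a;Y_a)/H_a\ll1$.

Now $\Delta_{I_a}$ is a function of $(X_a,Y_a)$. If its first argument is fixed and its second is uniform, it is an average of $|\cP_a|$ independent variables of mean zero, each bounded by $3$. By Hoeffding's inequality it then satisfies $\E\exp(c|\cP_a|\Delta^2)\le2$ for an absolute $c>0$. The variational inequality for relative entropy gives
\[c|\cP_a|\,\E\Delta_{I_a}^2\le\mathbb I(X_a;Y_a)+\log2.\]
Since $|\cP_a|\gg_lH_a/\log H_a$, we have $\sum_{a\le A}\E\Delta_{I_a}^2/\log H_a\ll_l1$. The lemma follows because $\sum_a1/\log H_a$ diverges.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Comb}]
We may assume that $\eta$ is small, and it suffices to obtain errors $O(\eta)$. Take $(\lambda_l)$ from Lemma \ref{lemma:Mixing} and fix a large $z$. For $|F_i|\le1$ supported on an interval of length $H=H_a$, we have uniformly
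\begin{equation}
\frac1H\sum_n\E_{p\in\cP_a}\prod_iF_i(n+ph_i)=\frac1H\sum_n\E_{d\in\mathcal D_l}\prod_iF_i(n+dh_i)+o(1)\label{eq:Primes}
\end{equation}
as $H\to\infty$ and then $z'\to\infty$. To see this, split into classes modulo $\prod_{p\le z'}p$. As in \cite{FHK}, repeated use of Cauchy--Schwarz bounds the difference in terms of the $U^k$ norms of the normalized von Mangoldt function minus $1$ on the reduced classes. These norms tend to $0$ by \cite[Theorem 7.2]{GTLinear}, \cite{GTMobius} and \cite{GTZ}.

Choose $z'$, $H_0$, $A$ and $N$, in this order, so that the error in \eqref{eq:Primes} and the supremum in Lemma \ref{lemma:Entropy} are at most $\eta/V$ for every $l$ with $\lambda_l>0$. Let $J$ be the set of integers in $(N,N+H_A]$ coprime to $V$. Let $\Lambda_{l,I}$ be the translate of $\Lambda_l$ to $I$. For functions supported on $J\cap I$, the main term in \eqref{eq:Primes} is $\sigma_{l,a}\Lambda_{l,I}(F)$ for a constant $\sigma_{l,a}\gg1/V$.

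For $p\in\cP_a$ and $p\mid n$, give each vector $(n+ph_i)_i\in(J\cap I)^k$ the mass $p/(\sigma_{l,a}H_a|\cP_a|)$, and average these measures over $l,a,I$. The integral of $\prod_iF_i$ is then $\E_{l,a,I}\Lambda_{l,I}(F)+O(\eta)$. In particular the total mass is $1+O(\eta)$, so after normalizing we have a random vector with
\begin{equation}
\E\prod_iF_i(j_i)=\E_{l,a,I}\Lambda_{l,I}(F)+O(\eta)\label{eq:Compare}
\end{equation}
for all $F_i:J\to[-1,1]$.

Parts (1) and (2) hold by construction. We use the cells of the intervals of length $H_1$, which refine those at all larger scales. Then (4) follows from \eqref{eq:Compare} and Lemma \ref{lemma:Mixing}, and the first claim in (3) follows on taking all but one of the $F_i$ to be $1$. Finally, all the $n+dh_i$ are good if $n\equiv dn_p\pmod{p^{m+2}}$ for each $p\le k$ with $p\not\equiv1\pmod4$. This holds for a proportion $\gg_{k,m}1$ of the pairs counted by $\Lambda_{l,I}$, so \eqref{eq:Compare} gives the second claim.
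\end{proof}

\section{Sieve estimates}
The estimates in this section are of a standard kind. Let $\chi$ be the non-principal character modulo $4$, let $r=1*\chi$, and let $\tau$ be the divisor function. For $v\in\Z_p$ put $r_p(v)=\sum_{i\ge0,\,p^i\mid v}\chi(p)^i$.

Let $U=U(x)$ be a positive integer with no prime factor exceeding $\log x$, such that the least prime not dividing $U$ tends to infinity with $x$. We consider forms $L_i(n)=a_in+b_i$ for which $4\mid a_i$, the integer $a_i$ has the same prime factors as $U$, and $(b_i,U)=1$. We assume that $D=\prod_{i<i'}(a_ib_{i'}-a_{i'}b_i)$ is non-zero, and put
\[\Sigma=\sum_{p\mid D,\ p\nmid U}\frac1p.\]
The forms are \emph{small} if $0<a_i,b_i\le x^{o(1)}$.

\begin{lemma}\label{lemma:Estermann}
Let $\ell\le2$, and let $L_1,\dots,L_\ell$ be small, with $b_i\equiv1\pmod4$. If $q\le x^{1/20}$ is coprime to $U$, then for every $a$,
\[\frac qx\sum_{\substack{x<n\le2x\\ n\equiv a\ (\mathrm{mod}\ q)}}\prod_{i\le\ell}r(L_i(n))=2^\ell\prod_{p\nmid U}\E_{n\in a+q\Z_p}\prod_{i\le\ell}r_p(L_i(n))+O(x^{-1/20}).\]
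\end{lemma}
\begin{proof}
Tolev \cite{Tolev} showed that for $q'\le X$,
\[\sum_{\substack{v\le X\\ v\equiv a'\ (\mathrm{mod}\ q')}}r(v)=\frac{\pi}{4}\frac{M(a',q')}{q'^2}X+O\bigl((q'^{1/2}+X^{1/3})(a',q')^{1/2}X^{o(1)}\bigr),\]
where $M(a',q')$ counts the solutions of $u_1^2+u_2^2\equiv a'\pmod{q'}$. Writing the main term as an Euler product gives the case $\ell=1$.

For $\ell=2$ we use $r(v)=2\sum_{e\mid v,\,e^2<v}\chi(e)$ with $v=L_2(n)$. This is valid unless $v$ is a square, and the squares contribute negligibly. For each $e\le x^{1/2+o(1)}$ coprime to $U$ we apply Tolev's estimate with $q'=a_1[q,e]$, noting that $(a',q')\le q|D|$. After multiplication by $q/x$, the errors total $O(q^{3/2}x^{-1/6+o(1)})$. The main terms give the mean over $u\in(x,2x]$ of $\sum_{e^2<L_2(u)}\chi(e)\gamma(e)$, where
\[\gamma(e)=4\cdot\one_{(e,U)=1}\prod_{p\nmid U}\E_{n\in a+q\Z_p}r_p(L_1(n))\one_{L_2(n)\in e\Z_p}.\]
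Let $p^i\|e$ and $p^s\|q$. If $p\nmid qD$, the factor at $p$ is $p^{-i}$ for $i\ge1$ and $(1-\chi(p)/p)^{-1}$ for $i=0$. In general it is $O((i+s+1)(p^i,p^s)p^{-i})$. Hence $\chi\gamma$ is the convolution of $\chi(e)/e$ with a function $\gamma'$ satisfying $\sum_e|\gamma'(e)|e^{1/2}\le q^{1/2}x^{o(1)}$. Completing the sum over $e$ therefore costs $O(q^{1/2}x^{-1/4+o(1)})$, and the complete sum is the stated product.
\end{proof}

Fix a smooth real function $\psi$ supported on $[-1,1]$ with $\psi(0)\ne0$ and $\int_0^1\psi'(u)^2du=1$. Given a fixed positive integer $t_0$, put $R=x^{1/(100t_0)}$ and
\[\vartheta(v)=\frac{\phi(U)}{U}\log R\,\Bigl(\sum_{d\mid v}\mu(d)\psi\Bigl(\frac{\log d}{\log R}\Bigr)\Bigr)^2.\]

\begin{lemma}\label{lemma:Sieve}
Let $\ell\le t_0$. We have the following.
\begin{enumerate}
\item For any interval $I\subseteq[0,2x]$,
\[\frac1x\sum_{n\in I}\prod_{i\le\ell}\vartheta(L_i(n))=\frac{|I|}x+O(e^{O(\Sigma)}-1)+o(1).\]
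\item If the forms are as in Lemma \ref{lemma:Estermann} and $\Sigma=o(1)$, then
\[\E_{x<n\le2x}\prod_{i\le\ell}(r\vartheta)(L_i(n))=2^\ell+o(1).\]
\item If $L_1$ is small, then $\E_{x<n\le2x}(\tau^A\vartheta)(L_1(n))\ll_{A,t_0}1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\iota=0$ in part 1 and $\iota=1$ in part 2. Expand the squares, and evaluate each term by counting in a residue class or by Lemma \ref{lemma:Estermann}. The errors total $o(1)$. Write $\psi(u)=\int\varphi(\xi)e^{-(1+i\xi)u}d\xi$, where $\varphi$ decays rapidly. To the $j$th form attach variables $s_j=(1+i\xi_j)/\log R$ and $s_j'=(1+i\xi_j')/\log R$, and put $\omega_{j,p}=(1-p^{-s_j})(1-p^{-s_j'})$. Apart from the factor $|I|/x$ or $2^\ell$, the main term is
\[\Bigl(\frac{\phi(U)}U\log R\Bigr)^\ell\int\prod_{p\nmid U}\mathcal E_p\ \prod_{j\le\ell}\varphi(\xi_j)\varphi(\xi_j')\,d\xi_jd\xi_j',\]
where
\begin{align*}
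\mathcal E_p&=\E_{n\in\Z_p}\prod_{j:\,p\mid L_j(n)}\omega_{j,p}\,r_p(L_j(n))^\iota\\
&=1+\frac1p\sum_j\bigl(\omega_{j,p}(1+\iota\chi(p))-1\bigr)+O\Bigl(\frac1{p^2}+\frac{\one_{p\mid D}}p\Bigr).
\end{align*}
Let $\zeta_U$ and $L_U$ denote $\zeta$ and $L(\cdot,\chi)$ without the Euler factors at $p\mid U$. Up to a factor $1+o(1)+O(e^{O(\Sigma)}-1)$, the product over $p$ is
\[\prod_j\frac{\zeta_U(1+s_j+s_j')}{\zeta_U(1+s_j)\zeta_U(1+s_j')}\Bigl(\frac{L_U(1)L_U(1+s_j+s_j')}{L_U(1+s_j)L_U(1+s_j')}\Bigr)^\iota.\]
This is always $O((\log x)^{O(1)})$, so we may restrict to $|\xi_j|,|\xi_j'|\le(\log R)^{1/2}$. In that range $\zeta_U(1+s)\sim\phi(U)/(Us)$ and $L_U(1+s)\sim L_U(1)$. Parts 1 and 2 follow, since
\[\iint\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\varphi(\xi)\varphi(\xi')\,d\xi d\xi'=\int_0^1\psi'(u)^2du=1.\]

For part 3, Cauchy--Schwarz gives
\[\vartheta(v)\ll\frac{\phi(U)}U\log R\int|\varphi(\xi)|\prod_{p\mid v}\bigl|1-p^{-(1+i\xi)/\log R}\bigr|^2d\xi.\]
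By Shiu's theorem \cite{Shiu}, the mean along $L_1$ of $\tau(v)^A$ times this product is
\[\ll\frac{U}{\phi(U)\log x}\exp\Bigl(\sum_{p\le x^2}\frac{2^A}p\min\Bigl(2,\frac{(1+|\xi|)\log p}{\log R}\Bigr)^2\Bigr)\ll\frac{U(2+|\xi|)^{O_A(1)}}{\phi(U)\log x}.\]
Integrating over $\xi$ completes the proof.
\end{proof}

\section{Commuting dilations}
We now prove Proposition \ref{prop:Arith}. Throughout this section $z$ and $J$ are fixed and $x\to\infty$. Put
\[y=(\log x)^{1/2},\qquad y_0=\frac{\log y}{(\log\log y)^{1/2}},\qquad\beta=8^{t+1},\qquad Y=y^\beta.\]
Let $Q$ be the product of the primes $q\equiv3\pmod4$ with $z<q\le\max J$. Let $j^*$ be the largest divisor of $j$ coprime to $Q$, and put
\[W=4\prod_{j\in J}j^*\prod_{p\le y_0,\ p\nmid Q}p=y^{o(1)}.\]
If $j\in J$ is good, then Proposition \ref{prop:Comb}(1) shows that $j^*\in\cS$, and hence that $j/j^*\equiv1\pmod4$.

Let $\mathcal M$ be the set of primes $p\equiv1\pmod4$ in $(y^{1/2},y]$, and let $\mathcal A$ be the set of square-free integers up to $Y$ composed of these primes.

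\begin{lemma}\label{lemma:Seeds}
There are a positive multiple $w\le Y$ of $WQ$, a reduced class $b\pmod W$, and a set $\cC$ of $Y^{1-o(1)}$ integers $c\equiv b\pmod W$ coprime to $w$, such that
\[c+wj\in\mathcal A\qquad(c\in\cC,\ 0\le j\le\max J).\]
Each class modulo $Q$ contains $O_k(|\cC|/\phi(Q))$ elements of $\cC$.
\end{lemma}
\begin{proof}
The prime number theorem modulo $4$ gives $|\mathcal A|\gg_kY/\log Y$. By the upper bound sieve, each class modulo $WQ$ contains $O_k(|\mathcal A|/\phi(WQ))$ elements of $\mathcal A$. Let $b$ be the most popular class modulo $W$. It then contains $\gg_k\phi(Q)$ classes $b_a\pmod{WQ}$, with $0\le b_a<WQ$, which each hold at least $|\mathcal A|/(2\phi(WQ))$ elements. In the rest of this proof constants may depend on $J$.

Take a prime $M$ between $3Y/(WQ)$ and $6Y/(WQ)$, and identify $\Z/M\Z$ with $\{0,\dots,M-1\}$. Put
\[\nu_a(n)=\vartheta(b_a+WQn),\qquad f_a(n)=\nu_a(n)\one_{\mathcal A}(b_a+WQn).\]
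Here $\vartheta$ is formed with $M$ in place of $x$, with $U=WQ$, and with $t_0$ large in terms of $J$ and $k$. Then $R<y^{1/2}$, so $\vartheta$ is constant on $\mathcal A$, and we find that $\E f_a\gg1$. For independent uniform shifts $s_a\in\Z/M\Z$, put
\[\nu_{\mathbf s}(n)=\prod_a\nu_a(n+s_a),\qquad f_{\mathbf s}(n)=\prod_af_a(n+s_a).\]

The relative Szemer\'edi theorem of \cite{CFZ} says that if $0\le f_{\mathbf s}\le\nu_{\mathbf s}$, if $\E f_{\mathbf s}\gg1$, and if $\nu_{\mathbf s}$ satisfies the linear forms condition, then
\begin{equation}
\E_{n,d}\prod_{0\le j\le\max J}f_{\mathbf s}(n+jd)\gg1.\label{eq:RelSz}
\end{equation}
The condition asks that certain averages of products of $\nu_{\mathbf s}$ along fixed distinct non-zero linear forms be $1+o(1)$. The first and second moments in $\mathbf s$ of such an average have the shape
\[\E_{(n_i)}\prod_a\E_{s}\prod_i\nu_a(s+n_i),\]
where each difference $n_i-n_{i'}$ is uniform modulo $M$. Coincidences among the $n_i$ contribute $O(M^{-1+o(1)})$. Otherwise we cut the range of $s$ where an argument wraps around, and apply Lemma \ref{lemma:Sieve}(1). For each fixed $A$, the mean of $\prod_{p\mid n,\,p>y_0}(1+A/p)$ over $1\le n<M$ is $1+o(1)$. By H\"older's inequality, every moment of $e^{O(\Sigma)}-1$ is therefore $o(1)$. So both moments in $\mathbf s$ are $1+o(1)$, and the condition holds for almost all $\mathbf s$.

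The quantity $\E_nf_{\mathbf s}(n)$ has mean $\prod_a\E f_a\gg1$ and bounded second moment. Hence \eqref{eq:RelSz} holds for some $\mathbf s$. Since $f_{\mathbf s}\le M^{o(1)}$, its support contains $M^{2-o(1)}$ progressions, of which $M^{1-o(1)}$ share a non-zero difference. Each $f_a$ is supported in $[0,M/3]$. After translation by $s_a$ these are therefore progressions of integers, with a common difference $w'$ which is independent of $a$ and which we may take positive.

Put $w=WQw'$. In each class $b_a$ we have found $Y^{1-o(1)}$ suitable integers $c$. Only $O(Y/y^{1/2})$ elements of $\mathcal A$ share a prime with $w$. We discard these, and keep equally many $c$ in each class.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Arith}]
Delete from $\mathcal M$ the primes dividing $w$; they divide none of the numbers $c+wj$. Put
\[Z=(\Z/z\Z)^{\mathcal M}\times\Z/Q\Z,\qquad e_j(c)=\bigl(-(\one_{p\mid c+wj})_{p\in\mathcal M},\ j\overline c\bigr),\]
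where a bar denotes an inverse. For $u\in(\Z/z\Z)^{\mathcal M}$ put $[u]=\prod_pp^{u_p}$, using representatives $1\le u_p\le z$.

For each class $\sigma\pmod{wWQ}$, represented by $1\le\sigma\le wWQ$, choose an independent uniform integer $n_\sigma\in(x,2x]$ and put $s_\sigma=\sigma+wWQn_\sigma$. Given $j\in J$ and $(u,\alpha)\in Z$, define $v_0$ and $\sigma$ by
\begin{gather*}
v_0\equiv j\overline b\pmod W,\qquad v_0\equiv\alpha\pmod Q,\\
[u]\sigma\equiv wv_0-1\pmod{wWQ}.
\end{gather*}
Then $(1+[u]s_\sigma)/w$ is an integer congruent to $v_0$ modulo $WQ$, so
\[v=v(j,u,\alpha)=\frac{1+[u]s_\sigma}{wj^*}\]
is an integer. It is a linear form in $n_\sigma$ with leading coefficient $[u]WQ/j^*$. Take $U=WQ\prod_{p\in\mathcal M}p$. If $(\alpha,Q)=1$, this form satisfies the conditions of the previous section and is small. If $j$ is good then $v\equiv1\pmod4$. Taking $t_0=t$, we define
\[\nu(j,u,\alpha)=\frac{Q}{\phi(Q)}\one_{(\alpha,Q)=1}\,\vartheta(v),\qquad\varrho(j,u,\alpha)=\one_{j\text{ good}}\,r(v).\]
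Part (2) follows from Lemma \ref{lemma:Sieve}(3).

We next prove (1). Since $z>t$, the points indexed by $\mathbf i\ne\mathbf i'$ have the same $u$-coordinate only if
\[\prod_a\frac{c_a+wi_a}{c_a+wi_a'}=1.\]
If $i_a\ne i_a'$, this determines $c_a$ in terms of the other variables. So such a coincidence has probability $O(1/|\cC|)=O((\log x)^{-\beta/4})$. Both $\vartheta$ and $r\vartheta$ are $O(\tau^3\log x)$, and the mean of $\tau^{3t}$ along any of our forms is $O((\log x)^{8^t})$ by \cite{Shiu}. By H\"older's inequality and the choice of $\beta$, the coincidences contribute $o(1)$.

Now fix $g$ and the $c_a$ so that the $u$-coordinates are distinct and the $\alpha$-coordinates are coprime to $Q$. Forms with different $\sigma$ are independent. Two forms with the same $\sigma$ have determinant
\[\frac{WQ([u]-[u'])}{wj^*j'^*}\ne0.\]
The vectors $u,u'$ differ in $O(1)$ places, so the part of this integer coprime to $U$ is at most $y^{O(z)}$. Hence $\Sigma\ll_z\log y/(y_0\log y_0)=o(1)$. By Lemma \ref{lemma:Sieve}, the product of the weights $\vartheta$ has expectation $1+o(1)$. Under the extra hypotheses in (1), the product of the weights $r\vartheta$ has expectation $2^{|\mathcal I|}+o(1)$.

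It remains to average the conditions modulo $Q$. The average over $\alpha$ gives
\[\mathfrak s=\prod_{q\mid Q}\Bigl(1-\frac{n_q}q\Bigr)\Bigl(1-\frac1q\Bigr)^{-|\mathcal I|},\]
where $n_q$ is the number of distinct residues $\sum_ai_a\overline{c_a}\pmod q$. The factor at $q$ is always $1+O(1/q)$, and is $1+O(1/q^2)$ if $n_q=|\mathcal I|$. If the $c_a$ were uniform on the units modulo $Q$, these factors would be independent, and $n_q<|\mathcal I|$ would have probability $O(1/q)$ unless $q$ divides a difference within a block. We would then have $\E|\mathfrak s-1|\ll1/z+\delta$. By Lemma \ref{lemma:Seeds} the true distribution of the $c_a$ has density $O_k(1)$ with respect to the uniform one, so the same bound holds. This proves (1).

Finally we prove (3). Write $g=(u,\alpha)$. For each $c$, with probability $1-O(1/z)$ we have $u_p\ge2$ for every $p\mid\prod_{j\in B}(c+wj)$. By the estimates just made, the other $u$ contribute $O(1/z)$. For the remaining $u$, the point $g+e_j(c)$ has $[u]/(c+wj)$ in place of $[u]$. Define $N_0$ by $N_0\equiv0\pmod W$ and $N_0\equiv c\alpha\pmod Q$. The residue $v_0$ attached to $(j,g+e_j(c))$ satisfies $(c+wj)v_0\equiv N_0+j\pmod{WQ}$. Its class $\sigma$ therefore satisfies
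\[[u]\sigma\equiv(c+wj)(wv_0-1)\equiv wN_0-c\pmod{wWQ},\]
and so does not depend on $j\in B$. The integer $N=(c+[u]s_\sigma)/w$ is divisible by $W$ and is at most $x^{1+o(1)}$. As in \eqref{eq:Identity},
\[N+j=(c+wj)\,j^*\,v(j,g+e_j(c))\qquad(j\in B).\]
If $f(j,g+e_j(c))>0$, all three factors lie in $\cS$. For fixed $g$ and $c$, distinct values of $n_\sigma$ give distinct $N$. Since $\nu\le x^{o(1)}$, this proves (3).
\end{proof}

\section{Proof of Theorem \ref{theorem:Sequence}}
We take the objects supplied by Propositions \ref{prop:Comb} and \ref{prop:Arith}, and put $\theta=2^{-2^k}$. Functions below are real, and may depend on the randomness defining $\nu$ and $\varrho$. This randomness is included in all norms and inner products. A \emph{dual function at $j$} is a function
\[D(g)=\E_c\prod_{i\in B\setminus\{j\}}F_i\bigl(g+e_i(c)-e_j(c)\bigr),\]
where $B$ is a block containing $j$ and $|F_i|\le\nu(i,\cdot)+1$.

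\begin{lemma}\label{lemma:Dual}
If $D,D'$ are dual functions at $j$, then
\[\E(\nu(j,g)-1)D(g)D'(g)\ll\delta^\theta.\]
\end{lemma}
\begin{proof}
We consider averages of the form
\[S=\E\prod_{\mathbf i\in\mathcal I}F_{\mathbf i}\Bigl(g+\sum_ae_{i_a}(c_a)\Bigr),\qquad\mathcal I\subseteq\prod_aB_a.\]
Each factor is either \emph{known}, meaning that it is $\nu(j',\cdot)\pm1$ for some $j'$, or \emph{unknown}, in which case it is bounded in absolute value by some $\nu(j',\cdot)+1$. We carry along sets $T_a\subseteq B_a$ with two properties:
\begin{enumerate}[(i)]
\item every unknown factor has $i_a\in T_a$ for some $a$;
\item some factor $\nu-1$ has $i_a\notin T_a$ for all $a$.
\end{enumerate}
After translating $g$ by $e_j(c_1)+e_j(c_2)$, the average in the lemma has this form. Its indices are $(j,j)$, $(i,j)$ and $(j,i)$, and we take $T_a=B_a\setminus\{j\}$.

Suppose that some $T_a$ contains an element $b$. Translate $g$ by $-e_b(c_a)$, so that the factors with $i_a=b$ no longer depend on $c_a$. Let $\mathcal W$ be the product of their majorants $\nu+1$. By Cauchy--Schwarz and \eqref{eq:LF},
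\[S^2\ll\E\,\mathcal W\Bigl(\E_{c_a}\prod_{\mathbf i:\,i_a\ne b}F_{\mathbf i}\Bigr)^2.\]
Expand the square using variables $c_a',c_a''$, and translate $g$ by $e_b(c_a')+e_b(c_a'')$. We obtain an average of the same form, in which the coordinate $a$ has been replaced by two coordinates. A factor with $i_a=b$ has become known and has the entries $(b,b)$. Every other factor occurs twice, with the entries $(i_a,b)$ and $(b,i_a)$. The new indices are distinct. If we attach the set $T_a\setminus\{b\}$ to both new coordinates, then (i) and (ii) still hold.

This step lowers $\sum_a(2^{|T_a|}-1)$ by one. So after at most $2^k-2$ steps all the $T_a$ are empty, and the numbers of coordinates and of factors never exceed $t$. By (i) every factor is now known, and by (ii) at least one is of the form $\nu-1$. Expanding and using \eqref{eq:LF} shows that the final average is $O(\delta)$.
\end{proof}

For functions $F_1,\dots,F_k$ on $J\times Z$, put
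\[\Lambda(F_1,\dots,F_k)=\E\prod_{i=1}^kF_i\bigl(j_i,g+e_{j_i}(c)\bigr),\]
where $(j_i)$ is independent of all the other variables. We state the next two lemmas for the first argument of $\Lambda$, but they hold equally for each argument. We have $\Lambda(F_1,\dots,F_k)=\E(F_1\Psi)(j_1,g)$, where
\begin{equation}
\Psi(j,g)=\E_{c,j_2,\dots,j_k}\Bigl[\prod_{i=2}^kF_i\bigl(j_i,g+e_{j_i}(c)-e_j(c)\bigr)\Bigm|j_1=j\Bigr].\label{eq:Psi}
\end{equation}
We set $\Psi(j,\cdot)=0$ if $j_1$ never equals $j$. The following is the densification step of \cite{CFZ}.

\begin{lemma}\label{lemma:Dense}
If $|F_i|\le\nu+1$ for all $i$, then there is a function $F_1'$ with $|F_1'|\le1$ such that
\[\Lambda(F_1,\dots,F_k)^2\ll|\Lambda(F_1',F_2,\dots,F_k)|+\delta^\theta.\]
\end{lemma}
\begin{proof}
We evaluate all functions at $(j_1,g)$. Since $\Psi(j,\cdot)$ is an average of dual functions at $j$, Cauchy--Schwarz and Lemma \ref{lemma:Dual} give
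\[\Lambda(F_1,\dots,F_k)^2\ll\E(\nu+1)\Psi^2\ll\E\Psi^2+\delta^\theta.\]
Let $\Psi^*$ be \eqref{eq:Psi} with every $F_i$ replaced by $\nu+1$. Then $|\Psi|\le\Psi^*$, and $\E(\Psi^*-2^{k-1})^2\ll\delta$ by \eqref{eq:LF}. So the truncation $\Psi'$ of $\Psi$ to $[-2^{k-1},2^{k-1}]$ satisfies $\E\Psi^2=\E\Psi\Psi'+O(\delta^{1/2})$. We take $F_1'=2^{1-k}\Psi'$.
\end{proof}

Put $f^\sharp(j,g)=2$ if $j$ is good, and $f^\sharp(j,g)=0$ otherwise.

\begin{lemma}\label{lemma:Model}
If $|F_2|,\dots,|F_k|\le1$, then for every integer $s\ge1$,
\[\Lambda(f-f^\sharp,F_2,\dots,F_k)\ll s^{-1/8}+2^s(\eta^{1/2}+\delta^{\theta/2}).\]
\end{lemma}
\begin{proof}
In norms and inner products we now take $j$ uniform on $J$. We have $|\Psi|\le1$, so by Proposition \ref{prop:Comb}(3) the quantity to be bounded is $\langle f-f^\sharp,\Psi\rangle+O(\eta)$.

Write $j\sim j'$ if $j,j'$ are distinct elements of one cell and $\{j,j'\}$ is a block. For two random elements of a cell, a prime $q>z$ divides a non-zero difference with probability at most $1/q$. By Markov's inequality, $j\sim j'$ for all but a proportion $O(\delta)$ of such pairs. Let $M$ be the length of a cell, and define
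\[(TF)(j,g)=\frac1M\sum_{j'\sim j}\E_cF\bigl(j',g+e_{j'}(c)-e_j(c)\bigr).\]
This operator is self-adjoint, and is a contraction on $L^2$ and on $L^\infty$. Expanding the square and using the estimates for $f$ in Proposition \ref{prop:Arith}(1) gives
\begin{equation}
\|T(f-f^\sharp)\|^2\ll\delta.\label{eq:Pair}
\end{equation}

Put $\Theta=(1-T^2)^s\Psi$. Then $\Psi=\Theta+TF$ for some $F$, and both $|F|$ and $|\Theta|$ are at most $2^s$. The spectral theorem gives $\|\Theta\|^2\le\langle\Theta,\Psi\rangle\le1$ and $\|T\Theta\|\le s^{-1/2}$.

For fixed $g$ and $c$, let $\Theta_{g,c}$ be the function $j\mapsto\Theta(j,g+e_j(c))$ on $J$. Then
\[\E\|\Pi\Theta_{g,c}\|^2=\langle\Theta,T\Theta\rangle+O(4^s\delta)\le s^{-1/2}+O(4^s\delta).\]
We apply Proposition \ref{prop:Comb}(4) to $2^{-s}\Theta_{g,c}$ and the corresponding restrictions of $F_2,\dots,F_k$, and average. This gives
\[\|\Theta\|^2\le\langle\Theta,\Psi\rangle=\Lambda(\Theta,F_2,\dots,F_k)+O(2^s\eta)\ll s^{-1/4}+2^s(\eta+\delta^{1/2}).\]
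For each $j$, the function $\Theta=\Psi-TF$ is a linear combination of dual functions at $j$ whose coefficients have total size $O(2^s)$. Hence $\langle\nu,\Theta^2\rangle=\|\Theta\|^2+O(4^s\delta^\theta)$ by Lemma \ref{lemma:Dual}. Finally,
\[|\langle f-f^\sharp,\Psi\rangle|\le\langle\nu,\varrho^2\rangle^{1/2}\langle\nu,\Theta^2\rangle^{1/2}+2\|\Theta\|+2^s\|T(f-f^\sharp)\|,\]
and the lemma follows from Proposition \ref{prop:Arith}(2) and \eqref{eq:Pair}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:Sequence}]
Let $K\ge2$ and $f_K=\min(\varrho,K)\nu$, and put $A=(k+1)2^{k-1}$. By Proposition \ref{prop:Arith}(2), we have $\E|f-f_K|(j,g)\ll K^{-A}$ for every $j$. So Lemma \ref{lemma:Model} holds for $f_K$ with an additional error $O(K^{-A})$.

Write $\Lambda(f_K,\dots,f_K)-\Lambda(f^\sharp,\dots,f^\sharp)$ as a telescoping sum of $k$ terms. Each term has one argument equal to $f_K-f^\sharp$, and all its arguments are bounded by $K(\nu+1)$. We apply Lemma \ref{lemma:Dense} to the other $k-1$ arguments in turn, and then apply Lemma \ref{lemma:Model}. The difference is therefore
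\[\ll K^k\Bigl(K^{-A}+s^{-1/8}+2^s(\eta^{1/2}+\delta^{\theta/2})\Bigr)^{2^{1-k}},\]
with an implied constant depending only on $k$.

We choose $K$ large, then $s$ large, then $\eta$ small and then $z$ large, so that this is at most $c_0$ and so that $\delta$ is small compared with $c_0K^{-k}$. This fixes $J$ and the random vector $(j_i)$, which involves only finitely many tuples $\cH_1,\dots,\cH_L$. By Proposition \ref{prop:Comb}(3) we have $\Lambda(f^\sharp,\dots,f^\sharp)\ge2^kc_0$. Hence, for all large $x$,
\[\Lambda(\nu\one_{f>0},\dots,\nu\one_{f>0})\ge K^{-k}\Lambda(f_K,\dots,f_K)\ge c_0K^{-k}.\]
By Proposition \ref{prop:Arith}(3), there is a value $j_i=p(n+h_i)$ of the random vector for which $N+j_1,\dots,N+j_k\in\cS$ for $x^{1-o(1)}$ multiples $N\le x^{1+o(1)}$ of $p$. Since $p\equiv1\pmod4$, the numbers
\[(N+j_i)/p=(N/p+n)+h_i\qquad(1\le i\le k)\]
also lie in $\cS$. Taking $x=X^{1-\epsilon}$ with $\epsilon>0$ arbitrary completes the proof.
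\end{proof}

\end{document}
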